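\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\ve{\varepsilon}
\def\dd{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{\bf\Large $L^p$ Boundedness of Maximal Functions along Convex Curves
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42B25; Secondary 42B20.
\endgraf {\it Key words and phrases.} Maximal function, flat convex curve, lacunary set, incidence estimate.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}
{\small {\bf Abstract}\quad We determine all convex plane curves $(t,\gamma(t))$ whose maximal function is bounded on $L^p(\R^2)$, $2\le p<\infty$. The criterion involves only the tangent lines at the points $t=2^k$, and its local form characterizes almost everywhere differentiation along the curve. We also prove that if $t\gamma'(t)-\gamma(t)$ is doubling, then the maximal function is bounded for all $p>3/2$. This range is optimal. The proof uses an estimate of Szemer\'edi--Trotter type for tubes of arbitrary widths.}
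\end{minipage}
\end{center}

\section{Introduction}

The subject of this paper is the maximal function along the curve $\Gamma(t):=(t,\gamma(t))$,
$$M_\gamma f(x):=\sup_{r>0}\frac1r\int_0^r|f(x-\Gamma(t))|\dd t,\quad\forall\,x\in\R^2.$$
We always assume that $\gamma:[0,\infty)\to\R$ is continuous and convex, with $\gamma(0)=0$. It need not be smooth, and it may vanish to infinite order at the origin. We write $\gamma'$ for the right derivative. The companion of $M_\gamma$ is the Hilbert transform
$$H_\gamma f(x):=\mathrm{p.\,v.}\int_{-\infty}^\infty f(x-\Gamma(t))\,\frac{\mathrm dt}t,$$
where $\gamma$ is extended as an odd or even function.

Stein and Wainger \cite{SW} bounded both operators for well-curved $\Gamma$, and much work since then has asked what can replace curvature. Our starting point is the paper of Li and Yu \cite{LY} on variable flat curves, which names two underlying problems. One is Stein's conjecture on Lipschitz vector fields, for which see the recent solution \cite{O}. The other is to find general conditions on $\gamma$ giving $L^p$ bounds for $H_\gamma$. We take up this second problem for $M_\gamma$, where even the case $p=2$ had no complete answer.

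Let $h(t):=t\gamma'(t)-\gamma(t)$, and consider the doubling condition
\begin{center}
There is $d\in\mathbb N$ such that $h(2^dt)\ge2h(t)$ for all $t>0$.\quad(HD)
\end{center}
For odd $C^2$ curves with $\gamma'(0)=0$, Nagel, Vance, Wainger and Weinberg \cite{NVWW1} proved that $H_\gamma$ is bounded on $L^2$ if and only if (HD) holds. In \cite{NVWW2} they proved that (HD) is sufficient for the $L^2$ boundedness of $M_\gamma$. It is not necessary, and convexity alone is not sufficient; see Section 2.

Bounds for all $p>1$ are known under stronger hypotheses: doubling of $\gamma'$ \cite{CCC}, infinitesimal doubling of $h$ \cite{CCVWW}, or Ziesler's common generalization of the two \cite{Z}. See \cite{SeW,Zh} for variable curves. Under (HD) alone, Christ \cite{C} showed that $M_\gamma$ can be unbounded for some $p>1$, and variants of his lattice example reach every $p<3/2$; see \cite{SWWZ}. As far as we know, no bound for $M_\gamma$ below $L^2$ has been proved under (HD).

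Two questions thus remain. Which convex curves have a bounded maximal function? For which $p$ is (HD) sufficient? We answer the first for all $p\ge2$, and the second completely.

Fix $A\ge1$. Let $\mathcal L_0(A)$ consist of the subsets of $\R$ with at most one point. A set $\Lambda$ belongs to $\mathcal L_{n+1}(A)$ if there is $c\in\R$ such that $\Lambda\cap J\in\mathcal L_n(A)$ for every compact interval $J$ with $\dist(c,J)>A|J|$. These classes are closed under taking subsets. We call $\Lambda$ \emph{lacunary of finite order} if it belongs to some $\mathcal L_n(A)$. This is a form of the notion of Sj\"ogren and Sj\"olin \cite{SS}.

Put $a_k:=\gamma'(2^k)$ and $h_k:=h(2^k)$, so that the tangent line at $\Gamma(2^k)$ is $x_2=a_kx_1-h_k$. Our conditions concern its intercept and its slope:
\begin{enumerate}
\item[(L)] The set $\{h_k:k\in\Z\}$ is lacunary of finite order.
\item[(S)] There is $B\ge1$ such that $\#\{k\in\Z:\delta\le2^k|a_k-a|<2\delta\}\le B$ for all $a\in\R$ and $\delta>0$.
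\end{enumerate}

\begin{theorem}\label{t1}
The following are equivalent:
\begin{enumerate}
\item[\rm(i)] $M_\gamma$ is bounded on $L^p(\R^2)$ for some $p\in(1,\infty)$;
\item[\rm(ii)] $M_\gamma$ is bounded on $L^p(\R^2)$ for every $p\in[2,\infty]$;
\item[\rm(iii)] $\gamma$ satisfies {\rm(L)} and {\rm(S)}.
\end{enumerate}
The bound in {\rm(ii)} depends only on $n$, $A$ and $B$.
\end{theorem}

\begin{corollary}\label{c1}
If {\rm(L)} and {\rm(S)} hold with $k$ restricted to $k\le0$, then
$$\lim_{r\to0}\frac1r\int_0^rf(x-\Gamma(t))\dd t=f(x)\quad\text{almost everywhere}$$
for every $f\in L^2_{\rm loc}(\R^2)$. Otherwise this fails for some characteristic function $f$.
\end{corollary}

\begin{theorem}\label{t2}
If $\gamma$ satisfies {\rm(HD)}, then $M_\gamma$ is bounded on $L^p(\R^2)$ for every $p>3/2$, with a bound depending only on $p$ and $d$. There is a $C^\infty$ convex curve satisfying {\rm(HD)}, and vanishing to infinite order at $0$, for which $M_\gamma$ is unbounded on $L^p(\R^2)$ for every $p\in[1,3/2]$.
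\end{theorem}

In particular, for the odd curves of \cite{NVWW1}, the $L^2$ boundedness of $H_\gamma$ implies the $L^p$ boundedness of $M_\gamma$ for all $p>3/2$. We do not know whether (L) and (S) without (HD) suffice for $3/2<p<2$.

Several ideas come from earlier work. Condition (S) plays the role of the cone condition of Nagel and Stein \cite{NS}, imposed on all projections of the curve. The sufficiency proof combines the frequency splitting of \cite{NVWW2} with induction on the order, as for directional maximal operators \cite{NSW,SS}. Percolation on trees was introduced into Kakeya constructions by Bateman and Katz \cite{BK}. Our example in Theorem \ref{t2} follows \cite{C,SWWZ}, with a count that includes the endpoint.

The main new tool is Proposition \ref{inc}, an analogue of the Szemer\'edi--Trotter theorem \cite{ST}. Its proof thickens tubes and separates high from low frequencies, as in Guth, Solomon and Wang \cite{GSW}; see also \cite{DW}. Those estimates lose a small power of the width of the tubes. Here the widths and the number of directions are unrestricted, and no loss in either is allowed. We note that lacunary dilates of a fixed convex curve, studied in \cite{SWr,CW}, give a different operator.

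We write $f\ls g$ if $f\le Cg$ with $C$ depending only on fixed parameters, such as $n,A,B,d$ and exponents, and $f\approx g$ if $f\ls g\ls f$. The characteristic function of $E$ is $\chi_E$. Multiples of parallelograms and intervals are concentric dilates.

Section 2 discusses the conditions and gives examples. Section 3 contains three lemmas. The theorems are proved in Section 4.

\section{Curve $\gamma$}

By convexity, $h\ge0$ and
\begin{equation}\label{basic}
s(\gamma'(t)-\gamma'(s))\le h(t)-h(s)\le t(\gamma'(t)-\gamma'(s)),\quad\forall\,0<s\le t.
\end{equation}
Thus $h$ is nondecreasing, and $\gamma$ is affine on any interval where $h$ is constant. Let $I_k:=[2^k,2^{k+1}]$.

Once $2^k(a_k-a)$ is positive, it at least doubles at each step. Hence (S) says exactly that the length $N$ of a sequence
\begin{equation}\label{seq}
k_1<\dots<k_N,\qquad\delta\le2^{k_i}(a-a_{k_i})<2\delta,
\end{equation}
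is bounded independently of $a$ and $\delta$. For such a sequence let $y(t):=at-\gamma(t)$. Integrating $y'$, we find that for $i<N$,
\begin{equation}\label{sep}
y(2^{k_{i+1}})-y(2^{k_i})\ge\delta/2,\qquad\sup_{I_{k_i}}y-\inf_{I_{k_i}}y<2\delta.
\end{equation}

To describe the failure of (L), call a point an \emph{$A$-tree of depth $0$}. An \emph{$A$-tree of depth $n+1$} is a union $T^-\cup T^+$ of two $A$-trees of depth $n$ with
$$\min T^+-\max T^->A\max\{\diam T^-,\diam T^+\}.$$

\begin{lemma}\label{tree}
If $\Lambda$ contains no $A$-tree of depth $n+1$, then $\Lambda\in\mathcal L_n(A)$. If $\Lambda\in\mathcal L_n(A)$, then $\Lambda$ contains no $2A$-tree of depth $n+1$.
\end{lemma}

\begin{proof}
Both statements are clear for $n=0$, and we use induction. For the first, enlarge the convex hull of each $A$-tree $T\subset\Lambda$ of depth $n$ by $A\diam T$ on both sides. Any two of these compact intervals meet, since otherwise we obtain a tree of depth $n+1$. So some point $c$ lies in all of them. If $\dist(c,J)>A|J|$, then $\Lambda\cap J$ contains no $A$-tree of depth $n$, and hence belongs to $\mathcal L_{n-1}(A)$.

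For the second, given any $c$, one of the two halves of a $2A$-tree has convex hull $J$ with $\dist(c,J)>A|J|$. Apply the induction hypothesis to $\Lambda\cap J$.
\end{proof}

\begin{lemma}\label{hd}
Condition {\rm(HD)} implies {\rm(L)} and {\rm(S)}, with constants depending only on $d$.
\end{lemma}

\begin{proof}
An interval $[x,2x)$ contains at most $d$ of the $h_k$, and so no tree of depth $d$ formed from them. This gives (L) with $c=0$.

Consider \eqref{seq} with $N>d$, and let $k:=k_{N-d}$. Then $a_{k+d}\le a$, so \eqref{basic} gives $h_k\le h_{k+d}-h_k\le2^{d+1}\delta$. Since $y(2^{k_i})=h_{k_i}+2^{k_i}(a-a_{k_i})\ge0$, \eqref{sep} yields
$$(N-d-1)\delta/2\le y(2^k)\le(2^{d+1}+2)\delta.$$
This proves (S).
\end{proof}

The following examples are not used later. For $d_k\ge0$, the polygon $\gamma(t):=\sum_{k\ge1}d_k(2^{-k}t-1)_+$ has $h_k=\sum_{j\le k}d_j$ and $a_k=\sum_{j\le k}2^{-j}d_j$.
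\begin{enumerate}
\item[(i)] Let $d_k:=4^k$ if $k$ is a square, and $d_k:=0$ otherwise. Both $h$ and $\gamma'$ at least double at each corner, which gives (L) and (S). Condition (HD) fails.
\item[(ii)] Let $d_{j^2}:=2^j$, and $d_k:=0$ otherwise. Then (L) holds. With $a:=\lim a_k$, the numbers $2^k(a-a_k)$, $j^2\le k<(j+1)^2$, double from about $2^{-j}$ to about $2^j$. So (S) fails.
\item[(iii)] Let $d_k:=2^{2^{v+3}}$, where $2^v$ is the largest power of $2$ dividing $k$. For large $v$, $\{h_{i2^v}:0\le i<2^n\}$ is an $A$-tree, so (L) fails. Suppose $a_m\le a<a_{m+1}$ and $0\le k<m$, and let $j\in(k,m]$ be divisible by the largest power of $2$. Then $2^k(a-a_k)\approx\max\{2^k(a-a_m),2^{k-j}d_j\}$. As $k$ varies, the numbers $2^{k-j}d_j$ are distinct powers of $2$. So (S) holds.
\end{enumerate}
Thus neither condition in Theorem \ref{t1} can be omitted.

\section{Some Lemmas}

Define probability measures $\mu_k$, and operators $M_K$ for finite $K\subset\Z$, by
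$$\int f\dd\mu_k:=2^{-k}\int_{I_k}f(\Gamma(t))\dd t,\qquad M_Kf:=\max_{k\in K}|\mu_k*f|.$$
Since $M_\gamma f\approx\sup_k\mu_k*|f|$, bounding $M_\gamma$ amounts to bounding $M_K$ uniformly in $K$.

Given $a\in\R$ and $\delta>0$, put $W_k:=2^k|a_k-a|$ and $Z:=\{k:W_k<\delta\}$. A \emph{run} is a maximal interval of integers in $Z\cap\{a_k\le a\}$ or in $Z\cap\{a_k>a\}$. We call $k$ \emph{exceptional} if $a_k\le a<a_{k+1}$, or if exactly one of $k,k+1$ is in $Z$. Any other $k$ is either \emph{inner}, meaning that $k$ and $k+1$ lie in one run, or \emph{outer}, meaning that neither is in $Z$. In both cases $\gamma'-a$ does not change sign on $I_k$, and
\begin{equation}\label{range}
\tfrac12\min\{W_k,W_{k+1}\}\le2^k|\gamma'(t)-a|\le\max\{W_k,W_{k+1}\},\quad\forall\,t\in I_k.
\end{equation}
Summing geometric series, we see that (S) gives
\begin{equation}\label{geo}
\sum_{k\in Z}W_k/\delta\le2B,\qquad\sum_{k\notin Z}\delta/W_k\le2B.
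\end{equation}

\begin{lemma}\label{runs}
Assume {\rm(S)}. There are at most $B+2$ runs and at most $2B+5$ exceptional indices. On each run, $h_k$ varies by at most $6B\delta$.
\end{lemma}

\begin{proof}
On $\{a_k>a\}$ the sequence $W_k$ increases, so this set contains at most one run. On $\{a_k\le a\}$ we have $W_{k+1}\le2W_k$. So every run there, except possibly the last, is followed by an index with $\delta\le W_k<2\delta$. This gives both counts. By \eqref{basic}, $h_{k+1}-h_k\le2W_k+W_{k+1}$, and \eqref{geo} finishes the proof.
\end{proof}

For $0<\ve\le1/2$ and $1\le s\le2$, let $\nu_{k,s}$ be normalized length measure on the tangent segment
$$\{\Gamma(s2^k)+u(1,\gamma'(s2^k)):|u|\le\ve2^k\},$$
and let $\mu_k^\ve:=\int_1^2\nu_{k,s}\dd s$.

\begin{lemma}\label{four}
Assume {\rm(S)}, and let $\eta\ne0$ and $a:=-\xi/\eta$.
\begin{enumerate}
\item[\rm(i)] With $\delta:=1/|\eta|$, we have $\sum_{k\ \mathrm{outer}}|\widehat{\mu_k}(\xi,\eta)|^2\ls1$.
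\item[\rm(ii)] $\sum_{k\in\Z}|\widehat{\mu_k}(\xi,\eta)-\widehat{\mu_k^\ve}(\xi,\eta)|^2\ls\ve^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The phase $\varphi(t):=\xi t+\eta\gamma(t)$ has the monotone derivative $\eta(\gamma'-a)$. Let $\beta>0$, let $U$ be the convex hull of $\beta\varphi'(I_k)$, and let $b\in C^1(U)$. Integration by parts gives
\begin{equation}\label{ibp}
\Big|\int_{I_k}e^{-i\varphi}\varphi'\,b(\beta\varphi')\dd t\Big|\le2\sup_U|b|+\int_U|b'|.
\end{equation}
For outer $k$, take $\beta=2^k$ and $b(u)=1/u$. By \eqref{range}, $|\widehat{\mu_k}|\ls\delta/\min\{W_k,W_{k+1}\}$, and (i) follows from \eqref{geo}.

For (ii), take $\delta=1/(\ve|\eta|)$, $\beta=\ve2^k$ and $b(u)=u^{-1}(1-u^{-1}\sin u)$. Then $\widehat{\mu_k}-\widehat{\mu_k^\ve}$ is $\ve$ times the integral in \eqref{ibp}. We have $|b(u)|\ls\min\{|u|,|u|^{-1}\}$ and $|b'(u)|\ls\min\{1,u^{-2}\}$. So the integral is $O(1)$ for every $k$. It is $O(\max\{W_k,W_{k+1}\}/\delta)$ for inner $k$, and $O(\delta/\min\{W_k,W_{k+1}\})$ for outer $k$. Now use \eqref{geo} and Lemma \ref{runs}.
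\end{proof}

\begin{lemma}\label{vit}
For $k\in K$, let $R_k$ be a parallelogram centered at $0$ and let $p_k\in\R^2$. Suppose that $R_j\subset2R_k$ and $p_j\in R_k$ whenever $j<k$. Then
$$f\mapsto\max_{k\in K}\frac1{|\varrho R_k|}\int_{\varrho R_k}|f(\cdot-p_k-y)|\dd y$$
is bounded on $L^p$, $1<p\le\infty$, for every $\varrho\ge1$, with a bound depending only on $p$.
\end{lemma}

\begin{proof}
Consider the parallelograms $x-p_k+\varrho R_k$ on which the mean of $|f|$ exceeds a given level. Select a maximal disjoint family greedily, in decreasing order of $k$. Each $x-p_j+\varrho R_j$ under consideration meets a selected $Q$ of index $k\ge j$, so $x-p_j\in3Q$. Hence $x\in4Q\cup(3Q+p_k)$. This proves weak type $(1,1)$ with an absolute constant, and we interpolate with $L^\infty$.
\end{proof}

\section{Proof of the main results}

Fix a Schwartz function $\phi$ on $\R$ with $\widehat\phi=1$ on $[-1,1]$. Let $P_w$ be convolution with $w^{-1}\phi(\cdot/w)$ in the second variable.

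\subsection{Sufficiency in Theorem \ref{t1}}

By interpolation with $L^\infty$, the implication (iii)$\Rightarrow$(ii) follows from the next proposition.

\begin{proposition}
Assume {\rm(S)}. If $\Lambda_K:=\{h_k,h_{k+1}:k\in K\}\in\mathcal L_n(A)$, then $\|M_K\|_{L^2\to L^2}\le C_n$, where $C_n$ depends only on $n$, $A$ and $B$.
\end{proposition}

\begin{proof}
If $n=0$, the arcs $\Gamma(I_k)$, $k\in K$, lie on one line, and the one-dimensional maximal theorem applies.

Let $n\ge1$, and let $c$ be as in the definition of $\mathcal L_n(A)$. The indices with $h_k=h_{k+1}=c$ are covered by the case $n=0$, and at most one index has $h_k<c<h_{k+1}$. After splitting $K$, we may therefore assume that
$$w_k:=\max\{|h_k-c|,|h_{k+1}-c|\}>0,$$
and that either $h_k\ge c$ for all $k\in K$ (the \emph{right case}) or $h_{k+1}\le c$ for all $k\in K$ (the \emph{left case}).

Let $\lambda:=1+1/(2A)$ and $K_m:=\{k\in K:\lambda^m\le w_k<\lambda^{m+1}\}$. Remove from $K_m$ its smallest element in the right case, and its largest in the left case. For the remaining $k$, both $h_k$ and $h_{k+1}$ lie in $J:=c\pm[\lambda^m,\lambda^{m+1}]$. As $\dist(c,J)>A|J|$, induction gives
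\begin{equation}\label{ind}
\|M_{K_m}\|_{L^2\to L^2}\le C_{n-1}+1.
\end{equation}

\emph{Low frequencies.} For $t\in I_k$, \eqref{basic} gives
$$|\gamma(t)+c-a_kt|=|c-h(t)+t(\gamma'(t)-a_k)|\le3w_k.$$
Thus $\Gamma(I_k)+(0,c)\subset R_k:=\{(u,v):|u|\le2^{k+1},\ |v-a_ku|\le3w_k\}$. Let $M_2$ be the Hardy--Littlewood operator in the second variable. For $k\in K_m$ and $|v|\le6w_k$ we have $|P_{\lambda^m}f(z)|\ls M_2f(z+(0,v))$. Hence
$$|\mu_k*P_{\lambda^m}f(x)|\ls\frac1{|R_k|}\int_{R_k}M_2f(x+(0,c)-y)\dd y.$$

In the right case, $j<k$ implies $w_j\le w_k$ and $2^{j+1}(a_k-a_j)\le2(h_k-h_j)\le2w_k$. So $R_j\subset2R_k$, and Lemma \ref{vit} applies with $p_k=0$. In the left case, $a_*:=a_{\max K}$ satisfies $2^{k+1}(a_*-a_k)\le2w_k$. So $R_k\subset\{|u|\le2^{k+1},\ |v-a_*u|\le5w_k\}$, and the strong maximal theorem applies after a shear. In both cases
$$\Big\|\max_mM_{K_m}P_{\lambda^m}f\Big\|_2\ls\|f\|_2.$$

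\emph{High frequencies.} Let $\Omega_m$ be the set of $(\xi,\eta)$ such that $|\eta|\lambda^m\ge1$ and some $k\in K_m$ is not outer for $a=-\xi/\eta$, $\delta=1/|\eta|$. These sets have bounded overlap, by Lemma \ref{runs}. Indeed, at a fixed $(\xi,\eta)$ the exceptional indices account for at most $2B+5$ values of $m$. Over the inner indices of one run, $w_k$ varies by at most $6B\delta$, which allows only $O(1)$ values of $m$ with $\lambda^m\ge\delta$.

Write $f-P_{\lambda^m}f=f_m+g_m$, where $\widehat{f_m}$ vanishes off $\Omega_m$ and $\widehat{g_m}$ vanishes on $\Omega_m$. Wherever $\widehat{g_m}\ne0$, every $k\in K_m$ is outer. By \eqref{ind}, Lemma \ref{four}(i) and Plancherel's theorem,
\begin{align*}
\Big\|\max_mM_{K_m}(f_m+g_m)\Big\|_2^2
&\ls(C_{n-1}+1)^2\sum_m\|f_m\|_2^2+\sum_m\sum_{k\in K_m}\|\mu_k*g_m\|_2^2\\
&\ls(C_{n-1}+1)^2\|f\|_2^2.\qedhere
\end{align*}
\end{proof}

\subsection{Necessity in Theorem \ref{t1}, and Corollary \ref{c1}}

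\begin{proposition}\label{rand}
Let $k_0\in\Z\cup\{\infty\}$, and suppose that {\rm(L)} or {\rm(S)} fails with $k$ restricted to $k\le k_0$. For every $\ve>0$ there are a finite set $K\subset\{k\le k_0\}$ and a random Borel set $E\subset\R^2$ such that, for every $x\in\R^2$,
$$\mathbb P(x\in E)\le\ve,\qquad\mathbb P\big(x-\Gamma(I_k)\subset E\text{ for some }k\in K\big)\ge1-\ve.$$
\end{proposition}

\begin{proof}
{\bf Case 1} (S) fails. Take a sequence \eqref{seq} of length $N+1$, and let $K$ consist of its first $N$ terms. Select each strip $\{j\delta\le x_2-ax_1\le(j+3)\delta\}$, $j\in\Z$, independently with probability $N^{-1/2}$, and let $E$ be the union of the selected strips. Then $\mathbb P(x\in E)\le4N^{-1/2}$.

By \eqref{sep}, each arc $x-\Gamma(I_k)$, $k\in K$, lies in a strip, and a strip contains at most seven of these arcs. So the probability that no arc lies in $E$ is at most $e^{-\sqrt N/7}$. Take $N$ large.

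{\bf Case 2} (L) fails. For $q\in(0,1]$, define $\rho_0:=1$ and $\rho_{j+1}:=q(2\rho_j-\rho_j^2)$. If $q=1/2$, then $1/\rho_{j+1}\ge1/\rho_j+1/2$, so $\rho_j\to0$. By continuity we can fix $n$, and then $A\ge6$, so that $\rho_n<\ve$ for $q=1/2+3/A$. Fix $l$ with $2^l\ge6A$.

By Lemma \ref{tree}, $\{h_k:k\le k_0\}$ contains an $A$-tree of depth $n+l$. Call its constituent trees of depth $l$ \emph{leaves}, and those of greater depth \emph{nodes}. To each leaf attach an index $k\le k_0$ such that $h_k$ is its smallest point. A leaf has $2^l$ points, so $h_{k+l}$ lies in its convex hull. Let $K$ be the set of attached indices.

Consider a node $T=T^-\cup T^+$. Put $c:=\max T^-$, $g:=\min T^+-c$ and $a:=a_{k^*+l}$, where $k^*$ is the largest index attached to a leaf of $T^+$. Let $k$ be attached to a leaf of $T^\pm$, and let $t\in I_k$. We have
$$at-\gamma(t)=h(t)+t(a-\gamma'(t)),$$
and $h(t)$ lies in the convex hull of $T^\pm$, which has length at most $g/A$. For $T^+$, \eqref{basic} gives $0\le t(a-\gamma'(t))\le g/A$. For $T^-$ it gives
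$$0\le t(a_{k+l}-\gamma'(t))+t(a-a_{k+l})\le g/A+2^{1-l}\cdot3g\le2g/A.$$
So the linear form $\pi_T(x):=(ax_1-x_2)/g$ and the number $c_T:=c/g$ satisfy
\begin{equation}\label{split}
|\pi_T(\Gamma(t))-c_T-e^\pm|\le3/A,\qquad e^-:=0,\quad e^+:=1.
\end{equation}

Take independent $\theta_T$, uniform on $[0,2]$. Say that $T$ is \emph{open at $z$} if
$$\pi_T(z)+\theta_T\in[-3/A,1+3/A]+2\Z.$$
This event has probability $q$. Let $E$ be the set of $z$ for which some path from the root to a leaf has all its nodes open at $z$. By independence, $\mathbb P(z\in E)=\rho_n<\ve$.

Now fix $x$ and all the $\theta_T$. At each node $T$, at least one sign satisfies $\pi_T(x)+\theta_T-c_T-e^\pm\in[0,1]+2\Z$. Starting at the root and following these signs, we reach a leaf, with index $k$ say. By \eqref{split}, every node on this path is open at every point of $x-\Gamma(I_k)$. So this arc lies in $E$.
\end{proof}

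Suppose that (iii) of Theorem \ref{t1} fails. Take $K$ and $E$ as above, and a square $Q$ so large that $Q-\Gamma(I_k)\subset2Q$ for $k\in K$. Then
$$\mathbb E\|M_\gamma\chi_{E\cap2Q}\|_p^p\ge2^{-p}(1-\ve)|Q|,\qquad\mathbb E\|\chi_{E\cap2Q}\|_p^p\le4\ve|Q|.$$
As $\ve$ is arbitrary, (i) fails. Since (ii) trivially implies (i), Theorem \ref{t1} is proved.

\begin{proof}[Proof of Corollary \ref{c1}]
Suppose the conditions hold for $k\le0$. Replace $\gamma$ on $[1,\infty)$ by its tangent line at $1$. The new curve satisfies (L) and (S), and convergence follows from Theorem \ref{t1} and the density of continuous functions.

Otherwise one of the conditions fails for $k\le-j$, for every $j\ge1$. For (S) this is clear. For (L) it follows from Lemma \ref{tree}, because a deep tree has a deep subtree avoiding any $j$ given points. Apply Proposition \ref{rand} with $k_0=-j$ and $\ve=2^{-j-1}$, and let $E$ be the union of the resulting sets.

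By the Borel--Cantelli lemma, each $x$ has the following property with probability at least $1/2$: $x\notin E$, and $x-\Gamma(I_k)\subset E$ for a sequence $k\to-\infty$. By Fubini's theorem, for some realization this holds on a set of positive measure. On that set $\chi_E=0$, while its averages have upper limit at least $1/2$.
\end{proof}

\subsection{The bound in Theorem \ref{t2}}

We first state the incidence estimate, whose proof comes last. For $k$ in a finite set of integers, let $\alpha_k\in\R$, let $\ell_k>0$ be increasing in $k$, and let $w_k$ be powers of $2$. Assume that
\begin{equation}\label{trans}
\ell_j|\alpha_k-\alpha_j|\ge w_j,\quad\forall\,j<k.
\end{equation}
A \emph{$k$-interval} is an interval $[i\ell_k,(i+1)\ell_k)$, $i\in\Z$. A \emph{$k$-segment} is a segment of slope $\alpha_k$ whose projection to the first axis is a $k$-interval. Put
$$\Psi_k(u,v):=\frac1{\ell_kw_k}\Big(1+\frac{|u|}{\ell_k}+\frac{|v-\alpha_ku|}{w_k}\Big)^{-3}.$$

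\begin{proposition}\label{inc}
For each $k$, let $\Sigma_k$ be a Borel set of finite measure which is a union of $k$-segments. Put $F:=\sum_k\chi_{\Sigma_k}$ and $\Phi:=\sum_k\Psi_k*\chi_{\Sigma_k}$. Then for $0<\kappa<1/2$ and $r\ge1$,
$$|\{F\ge r\}|\le C_\kappa r^{2\kappa-3}\|F\|_1+C_\kappa\int_{\{\Phi>r^\kappa\}}\Phi^2,$$
where $C_\kappa$ depends only on $\kappa$.
\end{proposition}

Assume (HD). The arcs with $h_{k+1}=0$ lie on one line, and at most one $k$ has $h_k=0<h_{k+1}$. So it suffices to bound $M_K$ when $h_k>0$ for all $k\in K$. Let $|E|<\infty$ and $0<\lambda<1$. Partition the set $G:=\{M_K\chi_E>\lambda\}$, which has finite measure, into Borel sets $G_k$ on which $\mu_k*\chi_E>\lambda$. Put $\ve:=\lambda/2$. By Lemmas \ref{hd} and \ref{four}(ii),
\begin{equation}\label{lin}
\lambda|G|\le C\lambda|E|^{1/2}|G|^{1/2}+\int_1^2\sum_k\int_{G_k}\nu_{k,s}*\chi_E\dd x\dd s.
\end{equation}

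Fix $s$. Let $t_k:=s2^k$, $p_k:=\Gamma(t_k)$, $\alpha_k:=\gamma'(t_k)$ and $\ell_k:=\ve2^k$. Let $w_k$ be the largest power of $2$ not exceeding $2^{-d-1}\ve h(t_k)$, and let
$$R_k:=\{(u,v):|u|\le\ell_k,\ |v-\alpha_ku|\le w_k\}.$$
For $k\ge j+d$, \eqref{basic} and (HD) give $\ell_j(\alpha_k-\alpha_j)\ge\ell_jh(t_j)/t_{j+d}\ge w_j$. They also give
\begin{align*}
|\gamma(t_j)-\alpha_kt_j|&=h(t_j)+t_j(\alpha_k-\alpha_j)\\
&\le h(t_j)+\sum_{j\le i<k}2^{j-i}h(t_{i+1})\ls2^{-(k-j)/(2d)}h(t_k).
\end{align*}
We can therefore split $K$ into $O(\log(1/\ve))$ residue classes, on each of which both \eqref{trans} and the hypotheses of Lemma \ref{vit} hold. For now, restrict $k$ to one class.

If $I$ is the $k$-interval containing $x_1$, set
$$f_k(x):=\frac1{3\ell_k}\int_{3I}\chi_{G_k-p_k}(u,x_2+\alpha_k(u-x_1))\dd u.$$
This function takes values in $[0,1]$ and is constant on $k$-segments. Moreover,
\begin{equation}\label{fk}
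\int f_k=|G_k|,\qquad\int_{G_k}\nu_{k,s}*\chi_E\le\frac32\int_Ef_k.
\end{equation}
Let $\Phi_0:=\sum_k\Psi_k*f_k$. We have $\Psi_k*f_k\ls\Psi_k*\chi_{G_k-p_k}$ and
$$\Psi_k\ls\sum_{i\ge0}2^{-i}|2^iR_k|^{-1}\chi_{2^iR_k}.$$
Since the $G_k$ are disjoint, Lemma \ref{vit} and duality give $\int\Phi_0^m\ls|G|$ for every integer $m\ge1$, with a constant depending on $m$.

Take independent $\theta_k$, uniform on $(0,1)$, and apply Proposition \ref{inc} to $\Sigma_k:=\{f_k>\theta_k\}$. At each point, $\Phi$ is a sum of independent, nonnegative, uniformly bounded random variables, and $\mathbb E\Phi=\Phi_0$. Expanding the power gives $\mathbb E\Phi^m\ls\Phi_0+\Phi_0^m$. Choosing $m$ with $\kappa(m-2)\ge3$, we obtain
$$\mathbb E|\{F\ge r\}|\ls r^{2\kappa-3}|G|,\quad\forall\,r\ge1.$$
Now $F$ is integer valued, $\mathbb EF=\sum_kf_k$, and $\kappa$ is arbitrarily small. So Jensen's inequality gives $\|\sum_kf_k\|_q^q\ls|G|$ for $1<q<3$.

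Let $3/2<p<\infty$ and $q:=p'$. We use \eqref{fk} and H\"older's inequality, sum over the residue classes, and insert the result in \eqref{lin}. This gives
$$\lambda|G|\ls\lambda|E|^{1/2}|G|^{1/2}+\log(2/\lambda)|E|^{1/p}|G|^{1/p'}.$$
Hence $|G|\ls(\lambda^{-1}\log(2/\lambda))^p|E|$. As $p>3/2$ is arbitrary, $M_K$ is of restricted weak type $(p,p)$ for every such $p$, uniformly in $K$. Marcinkiewicz interpolation gives the first assertion of Theorem \ref{t2}.

\subsection{The example in Theorem \ref{t2}}

Let $\psi$ be smooth and convex, with $\psi(t)=0$ for $t\le3/4$ and $\psi(t)=t-1$ for $t\ge5/4$. Put $e_k:=1$ for $k\ge0$, and $e_k:=2^{-4^m}$ for $-2^{m+1}<k\le-2^m$, $m\ge0$. The function
$$\gamma(t):=\sum_{k\in\Z}2^ke_k\psi(2^{-k}t)$$
is smooth and convex, and vanishes to infinite order at $0$. Since $e_k$ is nondecreasing, shifting the index of summation gives $h(2t)\ge2h(t)$.

For $2^{-k}t\in[5/4,3/2]$ we have $\gamma(t)=\sum_{j\le k}e_j(t-2^j)$. The sequence $e_k$ is constant on arbitrarily long blocks. Therefore, for any $N\ge2$ and $\theta\in[1,2]$, an invertible affine map sends $N$ consecutive straight pieces of the curve into the lines
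$$x_2=ix_1-2^{i+1}\theta,\qquad1\le i\le N.$$
Let $\sigma_i$ be normalized length measure on the image of the $i$th piece.

Suppose that $M_\gamma$ is bounded on $L^{3/2}$. By affine invariance and duality,
\begin{equation}\label{dual}
\Big\|\sum_i\int g_i(\cdot+y)\dd\sigma_i(y)\Big\|_3\le C\Big\|\sum_ig_i\Big\|_3,\quad\forall\,g_i\ge0,
\end{equation}
with $C$ independent of $N$ and $\theta$. Cutting off to large squares shows that \eqref{dual} also holds on $\R^2/\Z^2$.

Let $\omega$ be the characteristic function of $[-1/N,1/N]+\Z$, and take $g_i(x):=\omega(x_2-ix_1+2^{i+1}\theta)$. Any three of the integer vectors $(-i,1,2^{i+1})$ are linearly independent. Hence any three $g_i$ are independent as functions of $(x_1,x_2,\theta)\in\R^3/\Z^3$. Each has mean $2/N$, so $\|\sum_ig_i\|_3\ls1$ for some $\theta$.

The function on the left of \eqref{dual} is $\sum_i\omega(x_2-ix_1)$. For integers $1\le q\le N/2$ and $0\le b,c<q$ with $\gcd(b,q)=1$, consider the box
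$$|x_1-b/q|\le\frac1{2N^2},\qquad|x_2-c/q|\le\frac1{2N}.$$
These boxes are disjoint and have area $N^{-3}$. On such a box, each $i$ with $ib\equiv c\pmod q$ contributes $1$, and there are at least $N/(2q)$ such $i$. So the cube of the left side of \eqref{dual} is at least
$$\frac18\sum_{q\le N/2}\frac{\#\{0\le b<q:\gcd(b,q)=1\}}{q^2}\gs\log N.$$
This is a contradiction for large $N$. By interpolation with $L^\infty$, $M_\gamma$ is also unbounded for $p<3/2$.

\subsection{Proof of Proposition \ref{inc}}

Constants may depend on $\kappa$. By Chebyshev's inequality we may assume that $r$ is large. Put
$$\tau:=r^{2\kappa-1},\quad n:=\lceil3/\kappa\rceil,\quad D:=\lfloor r/(4n)\rfloor\ge14,\quad\mathcal E:=\int_{\{\Phi>r^\kappa\}}\Phi^2.$$

{\bf Step 1} (thickening). A \emph{$k$-tube} is a set
$$S=\{x:x_1\in I,\ x_2-\alpha_kx_1\in Y\},$$
where $I$ is a $k$-interval and $Y$ is a dyadic interval with $\delta_S:=|Y|\le w_k$. We write $\alpha_S,\ell_S,w_S$ for $\alpha_k,\ell_k,w_k$, and put $T_S:=S\cap\Sigma_k$.

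For each $k$, the maximal $k$-tubes with $|T_S|>\tau|S|$ are disjoint and cover almost all of $\Sigma_k$. If such a tube has $\delta_S=w_k$, then $\Psi_k*\chi_{\Sigma_k}\gs\tau$ on $S$. So a point where $\Phi\le r^\kappa$ lies in at most $Cr^{1-\kappa}\le r/2$ tubes of this kind.

Let $\mathcal S_k$ consist of the other maximal $k$-tubes, and let $\mathcal S:=\bigcup_k\mathcal S_k$. By maximality,
\begin{equation}\label{dens}
\tau|S|<|T_S|\le2\tau|S|,\quad\forall\,S\in\mathcal S.
\end{equation}
Since $|\{\Phi>r^\kappa\}|\le\mathcal E$, it suffices to estimate the set $X$ of points lying in at least $r/2$ of the sets $T_S$, $S\in\mathcal S$. Let $X_1$ be the set of $z\in X$ for which there are $\rho>0$ and $D$ tubes $S\in\mathcal S$ with
\begin{equation}\label{clique}
z\in T_S,\qquad\delta_S\le\rho<w_S.
\end{equation}

{\bf Step 2} (points without a common scale). We prove that
\begin{equation}\label{X2}
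|X\setminus X_1|\ls r^{-3}\|F\|_1+\mathcal E.
\end{equation}
Fix $x_1$, and consider the tubes of $\mathcal S$ meeting the vertical line at $x_1$. The section of $S$ is an interval of length $\delta_S$. Let $S^*$ be the union of the (at most two) dyadic intervals of that length which meet the section.

We define generations of dyadic intervals. Generation $0$ consists of all those of length $\max_kw_k$. The children of $Q$ are its maximal dyadic subintervals, possibly $Q$ itself, which lie in $S^*$ for at least $D$ tubes with $w_S\le|Q|$.

If $S\in\mathcal S_k$, $w_k\le|Q|$ and $S^*$ meets $Q$, then \eqref{dens} gives
$$\int_Q\Psi_k*\chi_{T_S}(x_1,y)\dd y\gs|T_S|/\ell_k\gs\tau|S^*|.$$
Hence the children of $Q$ have total length at most $C(D\tau)^{-1}\int_Q\Phi(x_1,y)\dd y$. Let $U_i\subset\R^2$ be the set whose section at each $x_1$ is the union of generation $i$. Since $D\tau\approx r^{2\kappa}$, integration in $x_1$ gives
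$$|U_1|\ls r^{-2\kappa}\|F\|_1,\qquad|U_{i+1}|\ls r^{-2\kappa}\int_{U_i}\Phi\le r^{-\kappa}|U_i|+\mathcal E.$$
Thus $|U_n|\ls r^{-3}\|F\|_1+\mathcal E$.

It remains to show that each $z=(x_1,y)\in X\setminus X_1$ lies in $U_n$. Take $2nD\le r/2$ tubes with $z\in T_S$. Order them by decreasing $\delta_S$, and cut the list into $n$ groups of $2D$. Let $\rho_i$ be the least $\delta_S$ in group $i$. We claim that $y$ lies in an interval $Q_i$ of generation $i$ with $|Q_i|\ge\rho_i$.

Start with the interval $Q_0\ni y$ of generation $0$, and suppose $Q_{i-1}$ has been found. All tubes of group $i$ have $\delta_S\le|Q_{i-1}|$. Since $z\notin X_1$, at least $D$ of them have $w_S\le|Q_{i-1}|$. The dyadic interval of length $\rho_i$ containing $y$ lies in $Q_{i-1}$, and in $S^*$ for each of these tubes. So it lies in a child $Q_i$ of $Q_{i-1}$. This proves the claim and \eqref{X2}.

{\bf Step 3} (points with a common scale). Put $\mathcal N:=\sum_{S\in\mathcal S}\chi_{9S}$ and $V:=\{\mathcal N\ge D/7\}$. We prove that
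\begin{equation}\label{X1}
r^2|X_1|\ls\tau^2\int_V\mathcal N^2.
\end{equation}
For tubes $S,S'\in\mathcal S$ with different indices, let $\Pi(S,S')$ be the intersection of the two infinite strips obtained by prolonging them. In the coordinates $(x_2-\alpha_Sx_1,\,x_2-\alpha_{S'}x_1)$, the set $T_S\cap T_{S'}$ lies in a product set, and \eqref{dens} gives
$$|T_S\cap T_{S'}|\le4\tau^2|\Pi(S,S')|.$$
Call the pair \emph{good} if $\Pi(S,S')\subset9S\cap9S'\cap V$. Then
$$\sum_{\text{good pairs}}|T_S\cap T_{S'}|\le4\tau^2\int_V\mathcal N^2.$$
So it suffices to show that every $z\in X_1$ lies in $T_S\cap T_{S'}$ for at least $\frac16\binom D2$ good pairs.

Fix $D$ tubes as in \eqref{clique}. They have different indices. For each of them, define the linear form $v_S(x):=(x_2-\alpha_Sx_1)/\delta_S$. By \eqref{trans}, any two satisfy $\rho\le\min\{\ell_S,\ell_{S'}\}|\alpha_S-\alpha_{S'}|$. Consequently,
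\begin{equation}\label{cross}
|v_S(x)|,|v_{S'}(x)|\le2\quad\Longrightarrow\quad z+x\in9S\cap9S',
\end{equation}
because the hypothesis forces $|x_1|\le4\min\{\ell_S,\ell_{S'}\}$. On $\Pi(S,S')-z$ we have $|v_S|,|v_{S'}|\le1$. In particular $\Pi(S,S')\subset9S\cap9S'$.

In each triple of these tubes, mark one pair $\{S,S'\}$ maximizing $|\det(v_S,v_{S'})|$. By Cramer's rule, the form $v_{S''}$ of the third tube is a combination of $v_S$ and $v_{S'}$ with coefficients in $[-1,1]$. Hence $|v_{S''}|\le2$ on $\Pi(S,S')-z$. Applying \eqref{cross} to $S$ and $S''$, we get
$$\Pi(S,S')\subset9S''.$$
So a pair marked in at least $(D-2)/6\ge D/7$ triples is good. The pairs marked less often account for at most $\binom D2(D-2)/6=\frac12\binom D3$ triples. A pair lies in $D-2$ triples, so there are at least $\frac12\binom D3/(D-2)=\frac16\binom D2$ good pairs. This proves \eqref{X1}.

{\bf Step 4} (orthogonality). Let $\mathcal N_k:=\sum_{S\in\mathcal S_k}\chi_{9S}$. The tubes of $\mathcal S_k$ are disjoint, and a shear turns them into rectangles parallel to the axes. By duality with the strong maximal operator, and by \eqref{dens},
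\begin{equation}\label{Nk}
\|\mathcal N_k\|_2^2\ls\sum_{S\in\mathcal S_k}|S|\le\tau^{-1}|\Sigma_k|.
\end{equation}
Take a Schwartz function $\beta\ge0$ with $\beta\ge1$ on $[-1,1]$ and $\widehat\beta$ supported in $(-1/2,1/2)$. Then
$$\mathcal N_k(x)\le\widetilde{\mathcal N}_k(x):=\int\mathcal N_k\big(x-u\ell_k(1,\alpha_k)\big)\beta(u)\dd u.$$
The Fourier transform of $\widetilde{\mathcal N}_k-P_{w_k}\widetilde{\mathcal N}_k$ vanishes outside
$$\{(\xi,\eta):|\xi+\alpha_k\eta|<1/(2\ell_k),\ |\eta|\ge1/w_k\}.$$
These sets are disjoint. Indeed, a point in the $j$th and the $k$th, $j<k$, would satisfy $|\alpha_k-\alpha_j||\eta|<1/\ell_j$, and hence $|\eta|<1/w_j$ by \eqref{trans}. Thus, by \eqref{Nk}, the function $H:=\sum_k(\widetilde{\mathcal N}_k-P_{w_k}\widetilde{\mathcal N}_k)$ satisfies
$$\|H\|_2^2\ls\tau^{-1}\|F\|_1.$$

For $S\in\mathcal S_k$, the values $\Psi_k(x-y)$, $y\in9S$, are mutually comparable. So \eqref{dens} gives
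$$|P_{w_k}\widetilde{\mathcal N}_k|\ls\Psi_k*\mathcal N_k\ls\tau^{-1}\Psi_k*\chi_{\Sigma_k}.$$
Therefore $\mathcal N\le|H|+C\tau^{-1}\Phi$. On $V\cap\{\Phi\le r^\kappa\}$ the last term is at most $Cr^{1-\kappa}\le\mathcal N/2$, so $\mathcal N\le2|H|$ there. It follows that
$$\int_V\mathcal N^2\ls\tau^{-1}\|F\|_1+\tau^{-2}\mathcal E.$$
By \eqref{X1}, $|X_1|\ls r^{2\kappa-3}\|F\|_1+\mathcal E$. Together with \eqref{X2}, this proves Proposition \ref{inc}, and hence Theorem \ref{t2}. \qed

\end{document}
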